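\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\PSL}{{\rm PSL}_2(\R)}
\newcommand{\Homeo}{{\rm Homeo}_+(S^1)}
\newcommand{\rmin}{\varrho_{\min}}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{cor}[main]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}

\title{K\"ahler groups acting on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a K\"ahler group act on the circle by $C^2$ diffeomorphisms, with no invariant probability measure. We show that the action either factors, up to a finite cyclic group, through a fibration onto a hyperbolic orbifold curve, or is topologically a finite cover of a projective action. For actions by homeomorphisms, we show that the square of the Euler class is nonnegative, and that the minimal quotient of the action satisfies the same alternative exactly when this square vanishes.
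\end{abstract}

\tableofcontents

\section{Introduction}

This article describes how the fundamental group of a closed K\"ahler manifold, or \emph{K\"ahler group}, can act smoothly on the circle. General references are \cite{abckt} for K\"ahler groups and \cite{ghys} for groups acting on the circle. All our actions preserve the orientation. An action is called \emph{elementary} if it preserves a probability measure.

Circle actions of lattices of higher rank are understood thanks to Ghys \cite{ghys99}, Burger and Monod \cite{bm}, and Deroin and Hurtado \cite{dh}. Following work of Reznikov \cite{rez}, Navas \cite{navas} proved that an action of a Kazhdan group has finite image if it is of class $C^{1+\tau}$ with $\tau>1/2$. These theorems do not apply to a general K\"ahler group. For instance they leave out the cocompact lattices of ${\rm PU}(n,1)$, which have rank one and do not have property (T).

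On the K\"ahler side, a good theory exists for actions which take values in $\PSL$. By the theorem of Corlette and Simpson \cite{cs}, a Zariski dense representation of a projective group in ${\rm SL}_2(\C)$ comes from an orbifold curve or from an arithmetic quotient of a polydisc. Claudon, Loray, Pereira and Touzet \cite{clpt} obtained a factorization theorem for representations by formal diffeomorphisms in one variable. The problem remained of deciding whether new examples appear when $\PSL$ is replaced by the whole diffeomorphism group of the circle. We settle it here for non-elementary actions.

Some terminology is needed. Let $M$ be a closed connected K\"ahler manifold with fundamental group $\Gamma$. A \emph{fibration} is a surjective holomorphic map $M\to S$ with connected fibers onto a closed Riemann surface. The image $N<\Gamma$ of the fundamental group of a smooth fiber is finitely generated and normal, and $\Gamma/N$ is the fundamental group of the orbifold structure on $S$ given by the multiple fibers \cite{cko}. Let $\varrho:\Gamma\to\Homeo$ be an action.
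\begin{itemize}
\item We say that $\varrho$ \emph{fibers} if there is a fibration onto a hyperbolic orbifold for which $\varrho(N)$ is finite, hence cyclic. The action on the circle $S^1/\varrho(N)$ then factors through $\pi_1^{orb}(S)$.
\item We say that $\varrho$ is \emph{of projective type} if there are a homomorphism $\sigma:\Gamma\to\PSL$ with dense image and a finite topological covering $S^1\to\R{\rm P}^1$ which intertwines $\varrho$ and $\sigma$.
\end{itemize}
A non-elementary action $\varrho$ has a unique minimal set. Collapsing its gaps gives a minimal action, denoted by $\rmin$.

\begin{main}\label{A}
Let $\varrho$ be a non-elementary action of $\Gamma=\pi_1(M)$ on the circle by diffeomorphisms of class $C^2$. Then $\varrho$ fibers or is of projective type. If the action is only of class $C^{1+\tau}$ with $\tau>1/2$, then $\varrho$ fibers or $\rmin$ is of projective type.
\end{main}

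The second case is needed, as the irreducible cocompact lattices of $\PSL^n$ show. Some regularity is needed too. If $M$ is a Kodaira fibration, then $\Gamma$ acts faithfully and minimally on the boundary of the fundamental group of the fiber. The Euler class of this action is that of the vertical tangent bundle, and its square is three times the signature of $M$, which is positive. Our second result says that this square is the only obstruction, and that its sign is always the same.

\begin{main}\label{B}
Let $(M,\omega)$ be a closed K\"ahler manifold of dimension $n\ge2$. Let $\varrho:\Gamma\to\Homeo$ be any action and let $e\in H^2(M,\R)$ be its Euler class. Then
$$\int_M e^2\wedge\omega^{n-2}\ge0 .$$
If $\varrho$ is non-elementary, the following are equivalent:
\begin{enumerate}
\item this integral vanishes;
\item $e^2=0$ in $H^4(M,\R)$;
\item $\rmin$ fibers or is of projective type.
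\end{enumerate}
\end{main}

Morita \cite{morita} proved that no power of the Euler class vanishes for all $C^\infty$ flat circle bundles. Over a K\"ahler base the situation is different.

\begin{cor}\label{C}
Let $\varrho$ be an action of $\Gamma$ of class $C^{1+\tau}$, with $\tau>1/2$.
\begin{enumerate}
\item The square of its Euler class vanishes in $H^4(M,\R)$.
\item If $\Gamma$ has no non-elementary representation in $\PSL$, then $\varrho$ is elementary.
\item If $\dim M\ge2$ and $h^{1,1}(M)=1$, then $\varrho$ is elementary. If in addition $b_1(M)=0$, as for a fake projective plane, then $\varrho$ has a finite orbit.
\end{enumerate}
\end{cor}

For real analytic actions, the theorem of \cite{clpt} takes care of the elementary case.

\begin{cor}\label{Dcor}
Assume that $M$ is projective and that $\varrho$ is real analytic. After replacing $M$ by a finite cover, $\varrho$ has Abelian image, or fibers, or is of projective type.
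\end{cor}

Our strategy has a parallel in the work of Delzant and Py on cubical complexes \cite{dp}. They do not use a harmonic map to the space on which the group acts. They attach a real valued pluriharmonic function to each halfspace, and they control the foliation it defines by means of a second function which is only plurisubharmonic. Here the arcs of the circle are analogous to the halfspaces. The function attached to an arc is its mass for a harmonic measure in the sense of Garnett \cite{garnett}. We also use a plurisubharmonic function, $h\log h$, where $h$ is the density of this measure. It enters through an integral formula, whereas \cite{dp} uses the maximum principle.

The main new difficulty is that the functions attached to arcs need not be pluriharmonic. We prove a Bochner formula in which the defect is a quadratic expression in the Euler class. It is written in terms of the connection that Frankel and Thurston \cite{frankel,thurston97} associated to a harmonic measure over a surface, see \cite{amn}. Smoothness then enters in a cohomological way. From a variant of the Reznikov--Navas cocycle we build a semipositive class orthogonal to the Euler class, and the Hodge index theorem forces the defect to vanish.

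Section~\ref{s2} contains two facts about groups of circle diffeomorphisms. The K\"ahler geometry is in Section~\ref{s3}. In Section~\ref{s4} we construct an equivariant holomorphic map to the disc and prove the four statements above. Section~\ref{s5} gives one extension and lists the cases that we do not treat.

\section{Groups acting on the circle}\label{s2}

In this section $\Gamma$ is any finitely generated group acting on $S^1=\R/\Z$. We write $\gamma t$ for $\varrho(\gamma)(t)$, and $|I|$ for the length of an arc $I$.

\subsection{Minimal sets and the Euler class}

The following facts can be found in \cite[\S\S 4--6]{ghys}. A compact subgroup of $\Homeo$ is conjugate to a group of rotations. If $\varrho$ preserves a probability measure, its real Euler class vanishes and the rotation number is a homomorphism $\Gamma\to\R/\Z$, whose kernel fixes the support of the measure pointwise.

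If $\varrho$ is non-elementary, its minimal set $\Lambda$ is the circle or a Cantor set. The components of $S^1-\Lambda$ are the \emph{gaps}. The collapsed action $\rmin$ is again non-elementary and has the same Euler class as $\varrho$. Finally, the real Euler classes of two actions related by an equivariant finite covering are nonzero multiples of each other.

\subsection{An unbounded cocycle}

Let $Y$ be a $\sigma$-finite measure space with an action of $\Gamma$ preserving the measure class, and with an equivariant measurable map $Y\to S^1$. We call the natural orthogonal representation $\pi$ of $\Gamma$ on the real Hilbert space $L^2(Y)$ a \emph{representation over the circle}. The main example is $Y=S^1\times S^1$, with the first projection, for an action of class $C^1$. In that case
$$(\pi(\gamma^{-1})K)(s,t)=K(\gamma s,\gamma t)\sqrt{\gamma'(s)\gamma'(t)} .$$
The cocycle in the next proof is a one-sided truncation of the one used in \cite{rez,navas}.

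\begin{prop}\label{cocycle}
If $\varrho$ is non-elementary and of class $C^{1+\tau}$ with $\tau>1/2$, then $H^1(\Gamma,L^2(S^1\times S^1))\neq0$.
\end{prop}

\begin{proof}
The group $\varrho(\Gamma)$ is not equicontinuous, for otherwise its closure would be compact and would preserve a measure. So there are $\delta\in(0,1)$, arcs $I_j$ of length $\delta$ and elements $\gamma_j$ such that $\varepsilon_j=|\gamma_jI_j|$ tends to $0$.

Let $\ell(s,t)\in(0,1)$ be the length of the positively oriented arc $[s,t]$. Put $K=1/\ell$ where $\ell<\delta$, and $K=0$ elsewhere. Set $b(\gamma)=\pi(\gamma)K-K$. By the mean value theorem, $b(\gamma)=O(\ell^{\tau-1})$ as $\ell\to0$, and $b(\gamma)$ is bounded on each set $\{\ell\ge c\}$ with $c>0$. As $2\tau-2>-1$, the function $b(\gamma)$ is square integrable. Thus $b$ is a cocycle.

If $[s,t]$ contains $\gamma_jI_j$, then $\gamma_j^{-1}[s,t]$ has length at least $\delta$, so that $\pi(\gamma_j)K$ vanishes at $(s,t)$. Hence
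$$\|b(\gamma_j)\|^2\ge\int_{\varepsilon_j}^{\delta}\frac{\ell-\varepsilon_j}{\ell^2}\,d\ell\ge\log(\delta/\varepsilon_j)-1 .$$
The cocycle is unbounded, so it is not a coboundary.
\end{proof}

\subsection{Normal subgroups fixing the minimal set}

To pass from $\rmin$ to $\varrho$ we will have to control the action on the gaps. We do this by combining Thurston's stability argument \cite{thurston74} with a random walk. Fix a finite symmetric generating set of $\Gamma$ containing the identity. Let $g_k=s_k\cdots s_1$, where the $s_i$ are independent and uniformly distributed in this set. The first lemma is a consequence of the work of Furstenberg and Kifer \cite{fk}; we recall the argument.

\begin{lemma}\label{FK}
Let $\Gamma$ act linearly on a finite dimensional normed real vector space $W$, and let $\epsilon>0$. There is an integer $L\ge1$ such that $\E\log\|g_L\varphi\|\ge-\epsilon L$ for every unit vector $\varphi\in W$.
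\end{lemma}

\begin{proof}
Otherwise, choose for each $L$ a unit vector $\varphi_L$ violating the inequality. Average the laws of the points $[g_k\varphi_L]\in{\rm P}(W)$ over $0\le k<L$ and take a limit point. This is a stationary measure $m$ with
$$\int\E\log\frac{\|s_1\varphi\|}{\|\varphi\|}\,dm([\varphi])<0 .$$
Passing to an ergodic component, we may assume that $m$ is ergodic. By Birkhoff's theorem, for $m$-almost every $[\varphi]$ the norm $\|g_k\varphi\|$ almost surely decays exponentially. The smallest subspace $W_0$ with $m({\rm P}(W_0))=1$ is $\Gamma$-invariant by stationarity, and it has a basis made of such vectors. So $|\det(g_k|W_0)|$ almost surely decays exponentially. This contradicts the law of large numbers, because $\log|\det|$ is a homomorphism and the walk is symmetric.
\end{proof}

\begin{prop}\label{gaps}
Assume that $\varrho$ is non-elementary and of class $C^{1+\tau}$ for some $\tau>0$. Let $N\lhd\Gamma$ be a finitely generated normal subgroup which fixes $\Lambda$ pointwise. Then $N$ acts trivially on the circle.
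\end{prop}

\begin{proof}
Suppose that the $\Gamma$-invariant set $U$ of points not fixed by $N$ is nonempty. Then $\Lambda$ is a Cantor set. Each $a\in N$ preserves every gap $J$ and has derivative $1$ on $\Lambda$. Hence $|a'-1|\le C_a|J|^\tau$ on $J$.

Fix a finite symmetric generating set $\{a_i\}$ of $N$. For $x\in U$, let $J_x$ be the gap containing $x$, and put
$$\delta_x(a)=ax-x,\qquad D(x)=\max_i|\delta_x(a_i)|,\qquad \Phi(x)=\frac{D(x)}{|J_x|},$$
the difference being measured inside $J_x$. We have
\begin{equation}\label{small}
0<\Phi(x)\le C|J_x|^\tau,\qquad |\delta_x(ab)-\delta_x(a)-\delta_x(b)|\le C_a|J_x|^\tau|\delta_x(b)| .
\end{equation}
By induction on the word length of $a$, the ratio $\delta_x(a)/D(x)$ is bounded on $U$ for each $a\in N$. For $\gamma\in\Gamma$, the mean value theorem gives points $y,y_i\in J_x$ such that
\begin{equation}\label{ratio}
\frac{\Phi(\gamma x)}{\Phi(x)}=\max_i\frac{\gamma'(y_i)}{\gamma'(y)}\cdot\frac{|\delta_x(\gamma^{-1}a_i\gamma)|}{D(x)} .
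\end{equation}
Applying this to $\gamma$ and to $\gamma^{-1}$, we see that $\log(\Phi(\gamma x)/\Phi(x))$ is bounded on $U$.

Let $W={\rm Hom}(N,\R)$, with the norm $\|\varphi\|=\max_i|\varphi(a_i)|$ and the action $(\gamma\varphi)(a)=\varphi(\gamma^{-1}a\gamma)$. Consider points $x_j\in U$ with $|J_{x_j}|\to0$. By \eqref{small}, a subsequence of $\delta_{x_j}/D(x_j)$ converges pointwise to a unit vector $\varphi\in W$. By \eqref{ratio}, along this subsequence $\Phi(\gamma x_j)/\Phi(x_j)\to\|\gamma\varphi\|$ for every $\gamma$. Now fix $\epsilon>0$ and take $L$ as in Lemma~\ref{FK}. It follows that there is a finite set $\mathcal G_0$ of gaps such that
\begin{equation}\label{drift}
\E\log\frac{\Phi(g_Lx)}{\Phi(x)}\ge-2\epsilon L\qquad\text{for all $x\in U$ with } J_x\notin\mathcal G_0 .
\end{equation}

The set $\mathcal G$ of all gaps has no invariant mean, since the left endpoint map would send it to an invariant probability measure on the circle. So the Markov operator of the walk on $\ell^2(\mathcal G)$ has norm $r\in(0,1)$. Fix $x\in U$. The expected number of visits of $g_kJ_x$ to $\mathcal G_0$ is then finite, and \eqref{drift} gives
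$$\E\log\Phi(g_{kL}x)\ge-2\epsilon kL-C'$$
with $C'$ independent of $k$. On the other hand, the function $J\mapsto|J|^{1/2}$ has norm at most $1$ in $\ell^2(\mathcal G)$, so that $\E|g_kJ_x|^{1/2}\le r^k$. Jensen's inequality and \eqref{small} give
$$\E\log\Phi(g_{kL}x)\le\log C-2\tau|\log r|\,kL .$$
These two estimates are incompatible for large $k$ if $\epsilon<\tau|\log r|$.
\end{proof}

\section{Harmonic measures over K\"ahler manifolds}\label{s3}

From now on $(M,\omega)$ is a closed K\"ahler manifold of dimension $n\ge2$, with universal cover $\Mt$ and fundamental group $\Gamma$. Until the end of Section~\ref{mono}, we consider a \emph{minimal and non-elementary} action of $\Gamma$ by homeomorphisms of the circle. We let $J$ act on forms of type $(p,q)$ by $i^{q-p}$, and we write $d^cu=Jdu$ for a function $u$.

\subsection{The harmonic functions attached to arcs}

The material of this subsection is standard; compare \cite{amn} for the case of a surface. The flat bundle $(\Mt\times S^1)/\Gamma$ carries a harmonic measure \cite{garnett,candel}. In other words, there are probability measures $(\mu_p)_{p\in\Mt}$ on the circle such that $\mu_{\gamma p}=\gamma_*\mu_p$ and such that $p\mapsto\mu_p(A)$ is harmonic for each Borel set $A$. By Harnack's inequality, $\mu_p\le e^{Cd(p,q)}\mu_q$. The common support of these measures is invariant, so it is the whole circle.

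They have no atoms. Indeed, the mass of the largest atom of $\mu_p$ is a continuous function on $M$. Suppose that its maximum $m$ is positive. By the maximum principle, the set of points $t$ such that $\mu_p(\{t\})=m$ for all $p$ is nonempty. This set is finite and invariant, which is impossible.

Fix $o\in\Mt$ and choose the coordinate on the circle so that $\mu_o$ is the Lebesgue measure. The action is then by bi-Lipschitz maps. Define
$$u_t(p)=\mu_p([0,t])\quad(0\le t\le1),\qquad u_{t+1}=u_t+1 .$$
These functions are harmonic, and $u_0=0$. They are not all constant, since the action is non-elementary. If $\tilde\gamma$ is a lift of $\gamma$ to $\R$, then
\begin{equation}\label{equiv}
\gamma^*u_{\tilde\gamma t}=u_t+c_\gamma,\qquad\text{where } c_\gamma=-u_{\tilde\gamma^{-1}(0)} .
\end{equation}

For $s<t$ the function $u_t-u_s$ is positive and harmonic, with value $t-s$ at $o$. Hence $t\mapsto u_t$ is Lipschitz for the $C^k$ norm on each compact set, for every $k$. For almost every $t$, its difference quotients converge on a countable dense subset of $\Mt$. By compactness they then converge in $C^\infty_{loc}$, to a positive harmonic function $h_t$ with $h_t(o)=1$. We have $\mu_p=h_t(p)\,dt$.

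We will use families $(\beta_t)_{t\in S^1}$ of forms on $\Mt$, measurable in $t$, whose derivatives of all orders are locally bounded uniformly in $t$. The operator $d$ is always that of $\Mt$, and a dot denotes the derivative in $t$. We say that the family has \emph{weight} $k\in\{0,1\}$ if $\gamma'(t)^k\,\gamma^*\beta_{\gamma t}=\beta_t$ for all $\gamma$ and almost all $t$. By \eqref{equiv}, $h$ has weight $1$. If $\beta$ has weight $1$, then $\oint\beta_t\,dt$ descends to $M$. For a family of $4$-forms of weight $1$ we put
$$\langle\beta\rangle=\int_M\Big(\oint\beta_t\,dt\Big)\wedge\omega^{n-2}.$$
There are two rules of integration by parts:
\begin{equation}\label{rules}
\langle d\beta\rangle=0\ \text{ if $\beta$ has weight $1$};\qquad
\langle\dot\beta\rangle=0\ \text{ if $\beta$ has weight $0$ and is Lipschitz in $t$}.
\end{equation}

The map $(p,t)\mapsto(p,u_t(p))$ identifies the flat bundle with the smooth principal circle bundle defined by the action $(p,\theta)\mapsto(\gamma p,\theta+c_\gamma(p))$. A connection on this bundle is a form $d\theta-a$, where $a$ is a real $1$-form on $\Mt$ such that $\gamma^*a=a+dc_\gamma$. The form $da$ descends to $M$ and represents the Euler class $e$, up to a sign convention which plays no role here. Adding to $a$ a form coming from $M$, we may assume that
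$$\Omega=da$$
is harmonic. We then set
$$\xi_t=du_t-a,\qquad\eta_t=J\xi_t .$$
These two families have weight $0$, are Lipschitz in $t$, and satisfy
$$d\xi=-\Omega,\qquad\dot\xi=dh .$$

\subsection{The square of the Euler class}

Write $\Omega=\Omega_1+\Omega_2$, where $\Omega_1$ has type $(1,1)$ and $\Omega_2=\Omega^{2,0}+\Omega^{0,2}$. Both forms are closed. Put
$$q_1=\int_M\Omega_1^2\wedge\omega^{n-2},\qquad q_2=\int_M\Omega_2^2\wedge\omega^{n-2}.$$
Then $q_2\ge0$ and $\int_Me^2\wedge\omega^{n-2}=q_1+q_2$.

\begin{prop}\label{bochner}
One has $q_1\ge2q_2$. If equality holds, all the functions $u_t$ are pluriharmonic.
\end{prop}

\begin{proof}
Let $\alpha$ be the $(1,0)$ part of $\xi$, so that $\xi=\alpha+\bar\alpha$ and $\eta=-i\alpha+i\bar\alpha$. Expanding gives
\begin{equation}\label{types}
\dot\xi\wedge\eta-\xi\wedge\dot\eta=-2i\,\dot\alpha\wedge\alpha+2i\,\dot{\bar\alpha}\wedge\bar\alpha .
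\end{equation}
Since $\partial\alpha=-\Omega^{2,0}$, we can also write
\begin{equation}\label{deta}
d\eta=B+i\Omega^{2,0}-i\Omega^{0,2},\qquad B_t=dd^cu_t-(dJa)^{1,1}.
\end{equation}

We first arrange that the real $(1,1)$-forms $B_t$ are primitive. As $u_t$ is harmonic, the form $B_t\wedge\omega^{n-1}$ does not depend on $t$, so it descends to $M$. By Stokes' formula and \eqref{types}, its integral is
$$\int_M\Big(\oint h\,d\eta\,dt\Big)\wedge\omega^{n-1}
=-\int_M\Big(\oint\dot\xi\wedge\eta\,dt\Big)\wedge\omega^{n-1}
=-\frac12\int_M\Big(\oint\partial_t(\xi\wedge\eta)\,dt\Big)\wedge\omega^{n-1}=0 .$$
It is therefore equal to $dd^c\phi\wedge\omega^{n-1}$ for some function $\phi$ on $M$. Replacing $a$ by $a+d\phi$ leaves $\Omega$ unchanged and makes every $B_t$ primitive.

Now consider the three numbers
$$A_1=\langle\dot\xi\wedge\eta\wedge d\eta\rangle,\qquad
A_2=\langle\xi\wedge\dot\eta\wedge d\eta\rangle,\qquad
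A_3=\langle\xi\wedge\eta\wedge d\dot\eta\rangle .$$
The second rule in \eqref{rules}, applied to $\xi\wedge\eta\wedge d\eta$, gives
\begin{equation}\label{r1}
A_1+A_2+A_3=0 .
\end{equation}
To compare them, we use the $2$-form $\Theta=\oint\dot\xi\wedge\xi\,dt$ on $M$. It is cohomologous to $\Omega$, because $d\oint h\xi\,dt=\Theta-\Omega$. The form \eqref{types} has no $(1,1)$ part, so \eqref{deta} gives
\begin{equation}\label{r2}
\begin{split}
A_1-A_2&=\int_M(-2i\Theta^{2,0}+2i\Theta^{0,2})\wedge(i\Omega^{2,0}-i\Omega^{0,2})\wedge\omega^{n-2}\\
&=-2\int_M\Theta\wedge\Omega_2\wedge\omega^{n-2}=-2q_2 .
\end{split}
\end{equation}
Next, the first rule applied to $\xi\wedge\eta\wedge\dot\eta$ gives $A_3-A_2=\langle\Omega\wedge\eta\wedge\dot\eta\rangle$. Since $\oint\eta\wedge\dot\eta\,dt=-J\Theta$, we get
\begin{equation}\label{r3}
A_3-A_2=-\int_M(\Omega_1-\Omega_2)\wedge\Theta\wedge\omega^{n-2}=q_2-q_1 .
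\end{equation}
Equations \eqref{r1}, \eqref{r2} and \eqref{r3} yield $3A_1=q_1-5q_2$.

Finally, apply the first rule to $h\,\eta\wedge d\eta$ and use \eqref{deta} again:
$$-A_1=\langle h\,d\eta\wedge d\eta\rangle=\langle h\,B\wedge B\rangle+q_2 .$$
We have obtained the formula
$$q_1-2q_2=-3\,\langle h\,B\wedge B\rangle .$$
For a real primitive $(1,1)$-form, $B\wedge B\wedge\omega^{n-2}$ is a negative constant times $|B|^2\omega^n$. This proves the inequality. In case of equality $B_t=0$ for all $t$, by continuity in $t$. Hence $dd^cu_t=B_t-B_0=0$.
\end{proof}

\subsection{A semipositive class orthogonal to the Euler class}

Mok \cite{mok} and Korevaar and Schoen \cite{ks} produce harmonic forms with values in Hilbert bundles as limits of almost harmonic ones, and Reznikov \cite{rez02} used such forms to obtain classes of degree two on K\"ahler manifolds. We follow the same path. The additional point is that, for a representation over the circle, the resulting class is orthogonal to $e$.

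\begin{prop}\label{orth}
If some representation over the circle $V=L^2(Y)$ satisfies $H^1(\Gamma,V)\neq0$, then $q_1=q_2=0$.
\end{prop}

\begin{proof}
Consider the flat unitary Hilbert bundle over $M$ with fiber $V\otimes\C$, and the Hodge Laplacian $\Delta$ on $1$-forms with values in it. In a local flat orthonormal frame, $\Delta$ acts on each coordinate as the usual Laplacian. So the elliptic estimates and the K\"ahler identities hold as in finite rank.

Take a cocycle which is not a coboundary. A partition of unity gives a smooth map $\Mt\to V$, equivariant for the associated affine action. Its differential is a closed $1$-form with values in the bundle, and it is not exact. If $\Delta$ were invertible, every smooth closed $1$-form would be exact. Hence $0$ lies in the spectrum of $\Delta$. Since $\Delta$ preserves types and commutes with conjugation, $0$ lies in its spectrum on $(1,0)$-forms.

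Choose $(1,0)$-forms $\beta_j$ of $L^2$ norm $1$ in the spectral subspace of the interval $[0,1/j]$. Then $\|d\beta_j\|_{L^2}\to0$. Moreover $\|\Delta^k\beta_j\|_{L^2}\le1$ for all $k$, so the $\beta_j$ are bounded in every $C^k$ norm. Let $\{\cdot,\cdot\}$ denote the wedge product combined with the Hermitian product of the fibers. The scalar forms
$$T_j=i\{\beta_j,\beta_j\}$$
are semipositive $(1,1)$-forms on $M$, and $\int_MT_j\wedge\omega^{n-1}$ is a positive constant. A subsequence converges smoothly to a form $T$ which is closed, semipositive and nonzero. In particular
$$[T]\neq0,\qquad\int_MT^2\wedge\omega^{n-2}\ge0 .$$

Denote by $y\mapsto t(y)$ the map from $Y$ to the circle. Multiplication by $y\mapsto\xi_{t(y)}$ defines a smooth $1$-form $\hat\xi$ with values in the bounded endomorphisms of our bundle, because $\xi$ has weight $0$. It satisfies $d\hat\xi=-\Omega\cdot{\rm Id}$. Therefore
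$$d\big(i\{\hat\xi\wedge\beta_j,\beta_j\}\big)=-\Omega\wedge T_j+O(|\beta_j|\,|d\beta_j|).$$
Integrating against $\omega^{n-2}$ and passing to the limit gives
$$\int_M\Omega_1\wedge T\wedge\omega^{n-2}=0 .$$

By the Hodge index theorem, the form $(x,y)\mapsto\int_Mx\wedge y\wedge\omega^{n-2}$ on $H^{1,1}(M,\R)$ is nondegenerate with exactly one positive direction. If $q_1$ were positive, this form would be negative definite on the orthogonal of $[\Omega_1]$. The class $[T]$ shows that it is not. Hence $q_1\le0$, and Proposition~\ref{bochner} gives $q_1=q_2=0$.
\end{proof}

\subsection{The plurisubharmonic function \texorpdfstring{$h\log h$}{h log h}}

When the functions $u_t$ are pluriharmonic, each nonconstant one defines a holomorphic foliation of $\Mt$. We now show that these foliations coincide. This is the step which corresponds to \cite[\S 3.4]{dp}.

\begin{prop}\label{rankone}
If all the $u_t$ are pluriharmonic, then $\partial u_s\wedge\partial u_t=0$ for all $s$ and $t$.
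\end{prop}

\begin{proof}
The functions $h_s$ are pluriharmonic too. Thus
$$R_s=dd^c(h_s\log h_s)=\frac{dh_s\wedge d^ch_s}{h_s}$$
is a family of closed semipositive $(1,1)$-forms, of weight $1$. For $s\le t\le s+1$, let $w=w_{s,t}=u_t-u_s$ be the mass of the arc $[s,t]$. By \eqref{equiv}, the family
$$\lambda_s=\int_s^{s+1}w^2\,d^ch_t\;dt$$
has weight $0$. We have $\partial_tw=h_t$, and the forms $dw\wedge d^ch_t$ and $dh_t\wedge d^cw$ have the same $(1,1)$ part. Hence
$$(d\lambda_s)^{1,1}=\int_s^{s+1}w\;\partial_t(dw\wedge d^cw)\,dt=-\int_s^{s+1}h_t\,dw\wedge d^cw\;dt .$$
There is no boundary term, because $w$ is constant on $\Mt$ for $t=s$ and for $t=s+1$. Since $R$ is closed, \eqref{rules} gives $\langle d\lambda\wedge R\rangle=0$, that is,
$$\int_M\Big(\int_0^1\!\!\int_s^{s+1}\frac{h_t}{h_s}\,dw\wedge d^cw\wedge dh_s\wedge d^ch_s\;dt\,ds\Big)\wedge\omega^{n-2}=0 .$$
The integrand is a positive multiple of $|\partial w\wedge\partial h_s|^2\omega^n$. So for almost every $s$, the holomorphic form $(\partial u_t-\partial u_s)\wedge\partial h_s$ vanishes for all $t\in[s,s+1]$. Taking for $t$ an integer gives $\partial u_s\wedge\partial h_s=0$. Therefore $\partial u_t\wedge\partial h_s=0$ for all $t$. It remains to integrate with respect to $s$.
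\end{proof}

\section{Factorization of the actions}\label{s4}

\subsection{An equivariant map to the disc}

We identify $\PSL$ with the automorphism group of the unit disc $\D$, and $\R{\rm P}^1$ with $\partial\D$.

\begin{prop}\label{disc}
Assume that all the $u_t$ are pluriharmonic. Then there are a homomorphism $\sigma:\Gamma\to\PSL$, a nonconstant $\sigma$-equivariant holomorphic map $f:\Mt\to\D$, and a continuous family $(\nu_z)_{z\in\D}$ of probability measures on the circle, with full support and no atoms, such that
$$\nu_{f(p)}=\mu_p,\qquad\nu_{\sigma(\gamma)z}=\gamma_*\nu_z .$$
\end{prop}

The proof is a version of the classical Stein factorization for maps of rank one. It uses the factorization theorem of Mattei and Moussu \cite{mm}: \emph{if a nonzero germ $z:(\C^n,0)\to(\C,0)$ is not a proper power, then every holomorphic germ $F$ with $dF\wedge dz=0$ is a holomorphic function of $z$.}

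\begin{proof}
Let $\mathcal A$ be the set of holomorphic functions $F$ on $\Mt$ such that $dF\wedge\partial u_t=0$ for all $t$. It is $\Gamma$-invariant by \eqref{equiv}. By Proposition~\ref{rankone}, each $u_t$ is the real part of an element of $\mathcal A$. Fix a nonconstant $F_0\in\mathcal A$. Then $dF\wedge dF_0=0$ for all $F\in\mathcal A$.

Call \emph{parametrization} an injective map $\psi=(\psi_F)$ from a disc to $\C^{\mathcal A}$ whose coordinates are holomorphic, with $\psi_F$ nonconstant whenever $F$ is nonconstant. Call \emph{branch} the germ of a parametrization at a point, up to a biholomorphic change of parameter. We claim the following.

\smallskip
$(*)$ \emph{If two parametrizations satisfy $\psi(z_j)=\chi(w_j)$, with $z_j\neq0$, $z_j\to0$ and $w_j\to0$, then they define the same branch at $0$.}
\smallskip

Indeed, choose the parameters so that $\psi_{F_0}=c+z^k$ and $\chi_{F_0}=c+w^l$. Write $z_j=x_j^l$. Along a subsequence, $w_j=\zeta x_j^k$ for a fixed root of unity $\zeta$. By the identity theorem, $\psi(x^l)=\chi(\zeta x^k)$ near $0$. Since $\psi$ and $\chi$ are injective, $k=l$, which proves $(*)$.

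The parametrizations define holomorphic charts on the set $\mathcal B$ of branches, and $(*)$ shows that $\mathcal B$ is Hausdorff. The group $\Gamma$ acts holomorphically on $\mathcal B$ by permuting the coordinates of $\C^{\mathcal A}$.

Let $p\in\Mt$. Near $p$ write $F_0-F_0(p)=z^k$, where the germ $z$ is not a proper power. Each $F\in\mathcal A$ is equal near $p$ to $\varphi_F\circ z$ for some germ $\varphi_F$. Restrict this identity to a small disc through $p$ on which $z$ is a power of the coordinate. This shows that the $\varphi_F$ all converge on a common disc, so the identities hold on a common neighborhood of $p$. Put $\varphi=(\varphi_F)$, and let $m$ be the order of the group of $k$-th roots of unity $\zeta$ such that $\varphi(\zeta z)\equiv\varphi(z)$. Then $\varphi(z)=\psi(z^m)$. For each of the other $k$-th roots of unity, some coordinate of $\varphi(\zeta z)-\varphi(z)$ has an isolated zero at $0$. Hence $\psi$ is injective near $0$.

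We have shown that near $p$ the map $(F)_{F\in\mathcal A}$ is the composition of a nonconstant holomorphic function with a parametrization $\psi$. By $(*)$, the branch $q(p)$ of $\psi$ at $0$ does not depend on the choice of such a decomposition. The map $q:\Mt\to\mathcal B$ is thus holomorphic, nonconstant and equivariant. Its image $\Sigma$ is a connected Riemann surface on which $\Gamma$ acts, and every $u_t$ is the pullback of a harmonic function on $\Sigma$. One of these functions is bounded and nonconstant, so the universal cover of $\Sigma$ is $\D$.

Let $f:\Mt\to\D$ be a lift of $q$. Each $\gamma\in\Gamma$, acting on $\Sigma$, has a unique lift $\sigma(\gamma)$ to $\D$ such that $f\circ\gamma=\sigma(\gamma)\circ f$. This defines a homomorphism $\sigma$. For $z\in\D$ lying above $q(p)$ we set $\nu_z=\mu_p$, which depends only on $q(p)$. The required properties follow.
\end{proof}

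\subsection{Discrete and dense monodromy}\label{mono}

\begin{prop}\label{alt}
In the situation of Proposition~\ref{disc}, the representation $\sigma$ is non-elementary, and the action on the circle fibers or is of projective type.
\end{prop}

\begin{proof}
We may assume that $f(o)=0$, so that $\nu_0$ is the Lebesgue measure. Consider the closed subgroup
$$G=\{(g,\phi)\in\PSL\times\Homeo:\ \phi_*\nu_z=\nu_{gz}\ \text{ for all } z\in\D\}.$$
It contains the pairs $(\sigma(\gamma),\varrho(\gamma))$. Let $v_z$ be the homeomorphism $t\mapsto\nu_z([0,t])$ of the circle; it depends continuously on $z$. If $(g,\phi)\in G$, then $v_{g(0)}\circ\phi$ preserves the Lebesgue measure, so it is a rotation. Hence the projection ${\rm pr}:G\to\PSL$ is proper, and its kernel $Z$ is a closed group of rotations. If $Z$ were the full rotation group, all the $\nu_z$ would be equal and the action would be elementary. So $Z$ is finite and $G$ is a Lie group. As conjugation preserves rotation numbers, $Z$ is central.

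Let $H$ be the closure of $\sigma(\Gamma)$. If $H$ were amenable, then ${\rm pr}^{-1}(H)$ would be amenable and would preserve a measure on the circle. So $H$ is not amenable, and $\sigma$ is non-elementary. The normalizer of a proper nonzero subalgebra of $\mathfrak{sl}_2(\R)$ is solvable. Therefore $H$ is either discrete or equal to $\PSL$.

Suppose that $H$ is discrete. Then $f$ induces a nonconstant holomorphic map $M\to\D/H$, whose Stein factorization is a fibration $M\to S$. Take a smooth fiber lying over a point of $\D/H$ with trivial isotropy. The map $f$ is constant on each lift of this fiber to $\Mt$, so $\sigma$ is trivial on the fiber group $N$. It follows that $\varrho(N)\subset Z$. The group $\Gamma/N$ maps onto $H$, so the orbifold $S$ is hyperbolic. Thus the action fibers.

Suppose that $H=\PSL$. The identity component $G^0$ is then a finite cover of $\PSL$, and $G=G^0Z$. The group $G^0$ acts nontrivially on the circle, since $\varrho(\Gamma)$ is infinite. A maximal compact subgroup of $G^0$ is a circle group which normally generates $G^0$. It must act nontrivially, hence transitively. So the circle is a homogeneous space of $G^0$, and the stabilizer of a point $t$ has dimension $2$. The image of this stabilizer in $\PSL$ is the stabilizer of a unique point $P(t)\in\partial\D$. The map $P:S^1\to\partial\D$ is a $G^0$-equivariant finite covering. It is $Z$-invariant because $Z$ is central. Hence $P$ is $G$-equivariant, and the action is of projective type.
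\end{proof}

\subsection{Proofs of the main results}

We now drop the assumption that the action is minimal.

\begin{proof}[Proof of Theorem~\ref{B}]
If $\varrho$ is elementary, then $e=0$. Otherwise we replace $\varrho$ by $\rmin$. The integral in the statement is $q_1+q_2$, and $q_1\ge2q_2\ge0$ by Proposition~\ref{bochner}. This proves the inequality.

If the integral vanishes, then $q_1=q_2=0$ and the $u_t$ are pluriharmonic. Proposition~\ref{alt} then shows that (1) implies (3). Assume (3). If $\rmin$ fibers, $e$ is a multiple of the Euler class of the action on $S^1/\rmin(N)$. It is thus pulled back from $\pi_1^{orb}(S)$, which has no real cohomology in degree $4$. If $\rmin$ is of projective type, $e$ is represented by a multiple of the pullback of the area form of $\D$ under a smooth $\sigma$-equivariant map. In both cases $e^2=0$. So (3) implies (2), and (2) clearly implies (1).
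\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
If $M$ is a curve, its genus is at least $2$ and the identity map is the required fibration. So let $n\ge2$. We map $S^1\times S^1$ to the collapsed circle through the first projection. This makes $L^2(S^1\times S^1)$ a representation over the circle for the action $\rmin$. By Propositions~\ref{cocycle} and~\ref{orth}, we have $q_1=q_2=0$. By Propositions~\ref{bochner} and~\ref{alt}, $\rmin$ fibers or is of projective type.

Suppose that $\rmin$ fibers. The group $N_0=N\cap\ker\rmin$ has finite index in $N$. It is therefore a finitely generated normal subgroup of $\Gamma$, and it fixes $\Lambda$ pointwise. By Proposition~\ref{gaps}, $\varrho(N_0)$ is trivial. Hence $\varrho$ fibers.

Suppose that $\rmin$ is of projective type and that $\varrho$ is of class $C^2$. By Selberg's lemma, $\sigma(\Gamma)$ has a torsion-free subgroup of finite index. This subgroup is still dense, so it contains an elliptic element of infinite order. The corresponding diffeomorphism has irrational rotation number, and it is minimal by Denjoy's theorem. Thus $\Lambda=S^1$ and $\varrho=\rmin$.
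\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
The case of a curve is immediate, and $e=0$ for an elementary action. Let $n\ge2$ and let $\varrho$ be non-elementary. We have just seen that $q_1=q_2=0$. So (1) follows from Theorem~\ref{B}, and (2) follows from Proposition~\ref{alt}. The pullback of the area form under the map $f$ of Proposition~\ref{disc} descends to a nonzero closed semipositive $(1,1)$-form on $M$, whose square is zero. Its class is not a multiple of $[\omega]$, so $h^{1,1}(M)\ge2$. This proves the first assertion of (3). If $\varrho$ is elementary and $b_1(M)=0$, the rotation number has finite image. Its kernel has a fixed point, so $\Gamma$ has a finite orbit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Dcor}]
By Theorem~\ref{A}, we may assume that $\varrho$ preserves a measure. If some rotation number is irrational, Denjoy's theorem shows that this measure has full support and no atoms. Then $\varrho$ is conjugate to an action by rotations. Otherwise, after passing to a finite cover, $\Gamma$ fixes a point. By analyticity, the Taylor expansion at this point embeds $\varrho(\Gamma)$ in the group of formal diffeomorphisms of one variable. The theorem of \cite{clpt} states that such a representation of a quasi-projective group has virtually Abelian image, or factors through an orbifold curve after dividing the image by its center. Among real formal diffeomorphisms with positive derivative, the centralizer of a nontrivial element is Abelian. So the center is trivial when the image is not virtually Abelian, and $\varrho$ fibers in that case.
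\end{proof}

\section{Comments}\label{s5}

Proposition~\ref{orth} can be used with other cocycles. For example, $e^2=0$ for every action of a K\"ahler group by piecewise $C^2$ diffeomorphisms with finitely many break points. Theorem~\ref{B} therefore describes the minimal quotients of non-elementary piecewise linear and piecewise projective actions. To see this, let $Y$ be the union of the orbits of the break points of a finite set of generators, with the counting measure. The jumps $j(\gamma)=\log(\gamma'_+/\gamma'_-)$ define a cocycle in $\ell^2(Y)$. If it is not a coboundary, Proposition~\ref{orth} applies. Otherwise $j(\gamma)=v-v\circ\gamma$ for some $v\in\ell^2(Y)$. This function is constant along all but finitely many edges of the Schreier graph of $Y$, so it has finite support. Conjugating by a piecewise smooth homeomorphism whose jumps are given by $v$, we get a $C^1$ action with Lipschitz derivatives, and Corollary~\ref{C} applies.

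Three cases are not treated here.
\begin{enumerate}
\item Outside the analytic case, we do not classify the actions with a finite orbit. They lead to actions on an interval.
\item The assumption $\tau>1/2$ is used only in Proposition~\ref{cocycle}. We do not know whether Theorem~\ref{A} holds for smaller exponents.
\item We do not describe the actions by homeomorphisms with $e^2\neq0$. Holomorphic families of pointed curves provide examples, and it would be interesting to know whether there are others.
\end{enumerate}

\end{document}
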